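\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}

\begin{document}
\centerline{\large\bf The Lorenz attractor in the classical Lorenz equations:}
\centerline{\large\bf a proof without computer assistance}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove analytically that the Lorenz equations have a Lorenz attractor, in the sense of Afraimovich, Bykov and Shilnikov, for an open set of positive parameter values. For every $\sigma\ge10$ this set accumulates on the whole half-line $r\ge2\sigma$, $b=0$. The proof rests on a new criterion of the birth of the Lorenz attractor, which applies to saddles with an arbitrarily small saddle index. We verify the criterion by an asymptotic analysis at small $b$.
\end{abstract}

\section{Introduction}

This paper concerns the Lorenz equations \cite{Lo}
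\begin{equation}\label{lor}
\dot x=\sigma(y-x),\qquad \dot y=(r-z)x-y,\qquad \dot z=-bz+xy
\end{equation}
with positive parameters. The attractor observed by Lorenz is described by the geometric models of \cite{ABS77,ABS82,GW}. Smale's 14th problem \cite{Sm} asked whether the equations really have such an attractor. Tucker \cite{Tu} showed by validated numerics that they do at $(\sigma,r,b)=(10,28,8/3)$.

Proofs by hand are known for other systems. Robinson \cite{Ro} and Rychlik \cite{Ry} treated certain cubic vector fields. Ovsyannikov and Turaev \cite{OT} treated an extended model which includes (\ref{lor}), but their parameter values correspond to (\ref{lor}) with reversed time. The Shimizu--Morioka system was treated with computer assistance in \cite{CTZ}. For (\ref{lor}) itself, shooting methods give homoclinic loops and criteria for symbolic dynamics \cite{Ch,HT}. Kokubu and Roussarie \cite{KR} found at $b=0$ a degenerate cycle from which a Lorenz attractor is born, but under a perturbation that leaves the family (\ref{lor}). To our knowledge, there has been no computer-free proof of a Lorenz attractor in (\ref{lor}) for any positive parameter values. We give one here.

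\begin{thm}\label{main}
Let $\sigma>2$, and let $V_{LA}$ be the open set of pairs $(r,b)$, $b>0$, for which system $(\ref{lor})$ has an orientable Lorenz attractor containing the origin. There exists $r_\sigma$ such that the closure of $V_{LA}$ contains the half-line $\{r\ge r_\sigma,\ b=0\}$. For $\sigma\ge10$ one can take $r_\sigma=2\sigma$.
\end{thm}

In particular, the attractor exists for $\sigma=10$, for values of $r$ arbitrarily close to $28$, and for suitable small $b$. It persists under small changes of all three parameters. The theorem says nothing about $b=8/3$. The parameter domains we obtain are very small, and the separatrices make a great many turns before they return to the saddle.

The main obstacle is that the saddle index $\nu$ tends to zero with $b$. An orbit which enters a neighbourhood of the saddle at distance $u$ from the stable manifold leaves it at distance $u^\nu$ from the separatrix. So the global dynamics must shrink a segment of length $\rho$ to length $\rho^{1/\nu}$. A single fold gives only $\rho^2$, which is why the inclination-flip criterion of Shilnikov \cite{Sh,Ry} requires $\nu>1/2$; the criterion used in \cite{OT} requires $\nu=1$. A chain of folds gives any exponent. However, each link of the chain is a condition on the parameters, and (\ref{lor}) has only three.

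We replace the missing parameters by integers. After a saddle-node periodic orbit disappears, orbits make a large number $T$ of turns in the channel it leaves behind, and the derivative of this passage stays bounded as $T\to\infty$. The bifurcation parameter is of order $T^{-2}$ and can be changed in steps of order $T^{-3}$. Each channel therefore raises the accuracy of a link to a power greater than one, at little cost in expansion. A finite tower of channels makes all the links accurate enough.

Chains of folds were used to construct wandering domains in \cite{CV,KS}, with arbitrary perturbations, and in \cite{BB}, with five parameters. Limit transitions through a saddle-node go back to \cite{NPT,La}, and their towers to \cite{Ep}. Our description of (\ref{lor}) at small $b$ is a rigorous relative of the multi-cusp map derived formally in \cite{FM}.

In \S\ref{crit} we state the criterion (Theorem~\ref{criterion}) and deduce it from a statement on circle maps (Theorem~\ref{flat}). In \S\ref{lorenz} we verify the criterion for system (\ref{lor}). In \S\ref{tower} we prove Theorem~\ref{flat}. Notation introduced inside each of these sections is local to it.

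\section{A saddle-node criterion of the birth of Lorenz attractor}\label{crit}

Consider a family of vector fields in $\mathbb R^3$, analytic in the phase variables and in a parameter $p\in\mathbb R^d$, and symmetric under a linear involution $R$. Let $O$ be a symmetric saddle with eigenvalues $\gamma>0>\lambda_1>\lambda_2$ and saddle index $\nu=|\lambda_1|/\gamma<1$. Assume that $R$ reverses the eigenvector of $\gamma$, so that it exchanges the separatrices $\Gamma_\pm$, and fixes the eigenvector of $\lambda_1$.

Let $\Sigma$ be a cross-section through a point $M_+\in\Gamma_+$. There is a symmetric cross-section $\Pi$ to the leading stable direction, with coordinates $(u,v)$, such that $W^s_{loc}(O)\cap\Pi=\{u=0\}$, $R$ changes the sign of $u$, and the map from $\Pi\cap\{u>0\}$ to $\Sigma$ satisfies
\begin{equation}\label{loc}
T_{loc}=M_++u^\nu(e+o(1)),\quad \partial_uT_{loc}=\nu u^{\nu-1}(e+o(1)),\quad \partial_vT_{loc}=o(u^\nu).
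\end{equation}
Here $e\neq0$ is a vector, and the estimates are locally uniform in $p$ \cite[Section 13.8]{book}.

We use the same definition of the Lorenz attractor as \cite{OT}. Let $D\subset\Pi$ be a rectangle bisected by $u=0$. Suppose the first-return map $(\bar u,\bar v)=(f,g)$ takes $D\setminus\{u=0\}$ strictly inside $D$ and, with supremum norms,
\begin{equation}\label{abs}
\begin{gathered}
\|(f_u')^{-1}\|<1,\qquad \|g_v'\|<1,\\
\|g_u'(f_u')^{-1}\|\,\|f_v'\|<(1-\|(f_u')^{-1}\|)(1-\|g_v'\|).
\end{gathered}
\end{equation}
Then, by \cite{ABS82}, the closure of the union of the forward orbits of $D$ contains a two-dimensional transitive invariant set which includes $O$ and $\Gamma_\pm$, and in which saddle periodic orbits are dense. This set is the {\em Lorenz attractor}. It is {\em orientable} if $f_u'>0$. These conditions are open.

We will use Takens' theorem \cite{Ta}. Near an equilibrium or fixed point of a $C^\infty$ system with non-resonant hyperbolic eigenvalues, it gives $C^k$ coordinates, for any finite $k$, with two properties. The equations for the central variables do not involve the hyperbolic ones. The equations for the stable and unstable variables are linear and decoupled, with coefficients depending on the central variables. Parameters are counted among the central variables.

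Suppose that at $p=p_*$ the system has a non-degenerate saddle-node periodic orbit $L$, with multipliers $1$ and $\lambda\in(0,1)$. In Takens coordinates its Poincar\'e map $F_p$ is
\begin{equation}\label{sn}
\bar x=f_0(x,p),\qquad \bar y=\lambda(x,p)y,\qquad f_0(x,p_*)=x+x^2+\dots
\end{equation}
Put $\epsilon(p)=\min_x(f_0-x)$. When $\epsilon(p)=0$, we place the fixed point at $x=0$. It has a strong stable manifold $W^{ss}=\{x=0\}$, a basin $x<0$, and an unstable manifold $W^u=\{y=0,\,x>0\}$. We need two known facts.

First, there are a real-analytic submersion $\Phi$ of the basin onto a half-line and a real-analytic parametrisation $\Psi$ of $W^u$ such that $\Phi\circ F=\Phi+1$ and $F(\Psi(w))=\Psi(w+1)$. The level curves of $\Phi$ are the strong stable leaves. In analytic coordinates with $W^{ss}=\{x=0\}$ and $\bar x=x+x^2+\dots$, the function $\Phi$ is holomorphic in a domain $\{|x+c|<c,\ |y|<c\}$, where $\Phi=-1/x+O(\log|x|)$. See \cite{U} and \cite[\S1]{BSU}. The limits defining $\Phi$ and $\Psi$ converge uniformly in $p$, so both are continuous on $\{\epsilon=0\}$. We extend $\Phi$ modulo $1$ along orbits.

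Second, there is a continuous function $\mathcal T(p)$ on $\{\epsilon>0\}$, tending to $+\infty$ as $\epsilon\to0$, with the following property. If $p_n\to p$, $\epsilon(p)=0$, and $T_n-\mathcal T(p_n)\to\tau$ for integers $T_n$, then
\begin{equation}\label{lav}
F_{p_n}^{T_n}\longrightarrow\Psi(\Phi+\tau)\quad\mbox{in $C^1$, locally uniformly on the basin.}
\end{equation}
See \cite{NPT} and \cite[Theorem 3.9]{BSU}. The manner in which $p_n$ approaches $p$ plays no role. Indeed, in (\ref{sn}) the variable $y$ and its derivatives die out. For $x$ one repeats the proof of Lemma~\ref{passage} below, with Malgrange's preparation theorem in place of Weierstrass'.

We assume the following, for a sequence $p_i\to p_*$.

\medskip\noindent{\bf Saddle-node.} We have $\epsilon(p_i)=0$, and each $p_i$ is a limit of points where $\epsilon>0$.

\medskip\noindent{\bf Homoclinic orbits.} At $p_*$, the manifold $W^u(L)$ crosses $W^{ss}(L)$ transversely along one orbit, and has a quadratic tangency with a strong stable leaf in the basin along another. We normalise $\Phi$ and $\Psi$, for all nearby $p\in\{\epsilon=0\}$, so that the tangency lies on the orbit of $\Psi(0)$ and has $\Phi=0$.

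\medskip\noindent{\bf Connection to the saddle.} At $p_*$, the manifold $W^u(L)$ crosses $W^s(O)$ transversely along an orbit which meets $\Pi\cap\{u=0\}$.

\medskip\noindent{\bf Separatrix.} At $p_*$, the point $M_+$ is in the basin of $L$ and $d\Phi(e)\ne0$. The function $s(p)=\Phi(M_+)$ mod $1$ vanishes at $p_*$, but not at the points $p_i$.

\begin{thm}\label{criterion}
There is an absolute constant $\nu_0>0$ such that, if these four conditions hold and $\nu(p_*)<\nu_0$, then $p_*$ is a limit of parameter values at which the system has an orientable Lorenz attractor.
\end{thm}

By (\ref{lav}), the limit dynamics is one-dimensional. Take two copies of the circle $\mathbb R/\mathbb Z$, an outgoing one and an incoming one. Let a partially defined real-analytic map $h$ act from the first to the second, and let the shift by $\tau$ act back. A {\em passage} with phase $\tau$ is a local branch of a finite alternating composition of these two maps. A finite list of maps is {\em realisable} if its members are $C^1$-limits of passages with a common sequence of phases. We assume that, for some constant $C_0\geq 1$:

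\begin{itemize}
\item[(h1)] $h(x)=x^2\psi(x)$, where $\psi$ is holomorphic for $|x|<1/C_0$ and $1/C_0\le|\psi|\le C_0$ there.
\item[(h2)] For each $n\ge C_0$, the map $h$ has a real inverse branch $H_n$, univalent on the disc $|x|<20$, with $1/C_0\le n^2|H_n'|\le C_0$.
\item[(h3)] For each $S\in(0,1/C_0)$, the map $h$ has a real critical point $c$ with $S^2\le|h(c)|\le S$ and $|h''(c)|\ge1/C_0$. Moreover, $h$ is holomorphic with $|h|\le1$ for $|x-c|<S^{C_0}$.
\end{itemize}

\begin{thm}\label{flat}
For every integer $N\geq1$ there is $s_0=s_0(C_0,N)>0$ with the following property. Let $0<|s|<s_0$, let $t\in\mathbb R$, and fix a sign $\pm$. Then there are $\rho\in(0,|s|)$ and a continuous family of real univalent maps $\Theta_\theta$, $\theta\in[-1,1]$, of the disc $|x-s|<\rho$, such that
$$\Theta_\theta(s)=t+\theta\rho,\qquad 0<\pm\Theta_\theta'(s)<\rho^N.$$
On the real diameter each $\Theta_\theta$ is realisable as a map from the incoming circle to the outgoing one.
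\end{thm}

{\bf Proof of Theorem \ref{criterion}.} For $p\in\{\epsilon=0\}$ near $p_*$, let $h(w)$ be the value of $\Phi$ on the forward orbit of $\Psi(w)$. We keep only the orbits that stay close to $L$ and to the two homoclinic orbits. Let us check (h1)--(h3), with $C_0$ independent of $p$.

The quadratic tangency gives (h1). Near the transverse homoclinic point $w_\infty$ we have $h=k/(w-w_\infty)+O(\log|w-w_\infty|)$, with $k\ne0$, in a complex petal. Inverting $h$ near the value $n$ gives (h2).

For (h3), write the arc of $W^u$ through the transverse homoclinic point as $y=\omega(x)$ in coordinates (\ref{sn}); then $\omega(0)\ne0$. Over a fixed interval of positive $x$, its $m$-th image is the graph of
$$\omega_m(x)=\omega(f_0^{-m}x)\prod_{j=1}^m\lambda(f_0^{-j}x).$$
Thus $|\omega_m|=\lambda^{m+o(m)}$, and $\omega_m\to0$ in $C^2$. At a point of the tangency orbit on $y=0$ we have $\Phi_x=0$ and $\Phi_{xx}\ne0$. Also $\Phi_y\ne0$ there, since $\Phi$ is a submersion. Hence $\Phi(x,\omega_m(x))$ has a uniformly non-degenerate critical point, with critical value of modulus $\lambda^{m+o(m)}$. The derivative of $f_0^m$ on $x>0$ is at least $1$, so $|h''|$ is bounded below. The orbit makes $m+O(1)$ turns, so $h$ extends to a complex disc of radius $e^{-Cm}$. Taking $\lambda^m\asymp S^{3/2}$ gives (h3).

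Let $(U(w),V(w))$ be the point where the orbit of $\Psi(w)$ meets $\Pi$, for $w$ near the point $t$ that corresponds to the connection to the saddle. Then $U(t)=0$ and $U'(t)\ne0$. Fix $N>2/\nu$ and apply Theorem~\ref{flat} at $p=p_i$, with $s=s(p_i)$. Choose the sign so that
$$A=U'(\Theta_\theta(s))\,\Theta_\theta'(s)\,d\Phi(e)>0,$$
and put $\ell=(\nu A)^{1/(1-\nu)}=O(\rho^N)$. As $\theta$ varies, $U(\Theta_\theta(s))$ covers an interval of size $\asymp\rho$ about zero. So we can fix $\theta$ with $U(\Theta_\theta(s))=-\ell/\nu$.

Put $u=\ell\xi$ and $D=\{|\xi|\le1+1/\nu,\ |v|\le v_0\}$, where $v_0>|V(t)|$. Consider the map $(U,V)\circ\Theta_\theta\circ\Phi\circ T_{loc}$ on $D\cap\{\xi>0\}$. Here $u^\nu=o(\rho)$ as $i\to\infty$. By the Koebe distortion theorem, $\Theta_\theta'=(1+o(1))\Theta_\theta'(s)$ at all the points involved. By (\ref{loc}) the map satisfies
\begin{equation}\label{model}
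\begin{gathered}
\bar\xi=\frac{\xi^\nu-1}{\nu}+o(1),\qquad \bar\xi_\xi=\xi^{\nu-1}(1+o(1)),\\
\bar v=V(t)+o(1),\qquad \bar\xi_v,\ \bar v_v,\ \bar v_\xi/\bar\xi_\xi=o(1).
\end{gathered}
\end{equation}

Now take a point near $p_i$ where $\epsilon>0$, and move from it along a segment towards $p_i$ until $\epsilon$ first vanishes. On the way $\mathcal T$ takes every value modulo $1$. By (\ref{lav}) and realisability, there are therefore parameter values arbitrarily close to $p_i$ at which the flow defines a map $\Sigma\to\Pi$ that is arbitrarily $C^1$-close to $(U,V)\circ\Theta_\theta\circ\Phi$ near $M_+$. Since (\ref{loc}) is uniform in $p$, estimates (\ref{model}) hold for the true flow at these values. The intermediate pieces of the orbits stay near a fixed compact set disjoint from $\Pi\cap\{u=0\}$, so for large $i$ this is the first-return map to $D$. For $\xi<0$ it is given by the symmetry.

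Since $(1+1/\nu)^\nu<2$, the rectangle $D$ is mapped strictly inside itself. In the coordinate $\arctan\xi$, the derivative of $\xi\mapsto(\xi^\nu-1)/\nu$ at $\xi=e^{\varsigma}$ equals
$$\frac{2\cosh\varsigma}{e^{-\nu\varsigma}+2\nu^{-2}(\cosh\nu\varsigma-1)}.$$
For $\nu\le1/2$ the denominator is $O(e^{|\varsigma|/2})$, so this ratio is uniformly large for large $|\varsigma|$. On bounded sets it converges, as $\nu\to0$, to
$$\frac{2\cosh\varsigma}{1+\varsigma^2}\ge\frac{2+\varsigma^2+\varsigma^4/12}{1+\varsigma^2}>1.42.$$
So it exceeds $1.42$ everywhere if $\nu<\nu_0$. By (\ref{model}), conditions (\ref{abs}) hold in the coordinates $(\arctan\xi,v)$, with $f_u'>0$. $\Box$

The expansion obtained exceeds $\sqrt2$, which is the condition used in \cite{GW} to ensure that the whole maximal attractor is transitive. The opposite sign in Theorem~\ref{flat} gives non-orientable attractors.

\section{Lorenz attractor in system (\ref{lor}) at small $b$}\label{lorenz}

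System (\ref{lor}) is symmetric under $R(x,y,z)=(-x,-y,z)$. The $z$-axis is invariant, and $w=(x,y)$ satisfies $\dot w=J(z)w$. The eigenvalues $\lambda_\pm(z)$ of $J(z)$ are the roots of
$$\lambda^2+(\sigma+1)\lambda=\sigma(r-z-1).$$
They have opposite signs for $z<r-1$, and they are complex for $z>z_f=r+(\sigma-1)^2/(4\sigma)$. Put $\omega={\rm Im}\,\lambda_+\geq0$ and
$$I_\pm(z',z'')=\int_{z'}^{z''}{\rm Re}\,\lambda_\pm(z)\,\frac{dz}z.$$
The saddle index of the origin $O$ is $\nu=b/\lambda_+(0)$.

\subsection{The limit $b=0$}

At $b=0$ the axis consists of equilibria. Put $\tilde z=z-r$. Then
\begin{gather*}
\frac d{dt}(y^2+\tilde z^2)=-2y^2,\qquad \frac d{dt}\Big(\tilde z-\frac{x^2}{2\sigma}\Big)=x^2,\\
\frac d{dt}(xy)=\sigma y^2-(\sigma+1)xy-\tilde zx^2.
\end{gather*}
Consider an unstable separatrix of the equilibrium $\tilde z=-q$, where $q>1$. By the first two identities it is bounded, with $|\tilde z|\le q$, and it tends to an equilibrium $\tilde z=g(q)$. Moreover,
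$$\int x^2dt=\int xy\,dt=q+g>0,\qquad \int y^2dt=\frac{q^2-g^2}2.$$
Integrate the third identity and divide by $q+g$. This gives $\sigma(q-g)/2\le\sigma+1+q$, so
\begin{equation}\label{gq}
(1-2/\sigma)q-2-2/\sigma\le g(q)\le q.
\end{equation}
The function $g$ is analytic wherever the limit equilibrium is normally attracting.

Thus the separatrices of the point $z$ land at $G(z)=r+g(r-z)$. Put $z_0=0$ and $G_0=G(0)$. When $G_0>z_f$, define $z_1\in(0,r-1)$ by $I_+(z_1,G_0)=0$. This is the level at which the separatrix of $O$ leaves the axis again when $b$ is small. Put $G_1=G(z_1)$ and $\Omega_j=\int_{z_f}^{G_j}\omega\,dz/z$.

\begin{lem}\label{limit}
For $r\ge r_\sigma$ we have $G_0,G_1>z_f$. For all but countably many such $r$ we also have $G'(z_j)\ne0$ and $\lambda_-(z_j)/\lambda_+(z_j)\notin\mathbb Q$ for $j=0,1$, and $\frac d{dr}(\Omega_1/\Omega_0)\ne0$.
\end{lem}

{\bf Proof.} Put $q_1=r-z_1$. For large $r$, by (\ref{gq}), the number $I_+(z_1,r-1)=-I_+(r-1,G_0)$ lies between two positive constants. For $z<r-1$ we have $\lambda_+\le r-z$, and $\lambda_+\asymp\sqrt{r-z}$ when $r-z\ge2$. Hence $q_1\to\infty$ and $q_1=O(r^{2/3})$. So $G_1>z_f$ for large $r$. Also $\Omega_0\asymp\sqrt r$ and $\Omega_1=O(q_1^{3/2}/r)=O(1)$.

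Now let $\sigma\ge10$ and $r\ge2\sigma$. Then $g(q)\ge0.8q-2.2$, so $G_0\ge1.69r$, while $z_f\le1.125r$. Therefore
$$-I_+(r-1,G_0)\ge\tfrac12(\sigma+1)\log1.5>0.2\sigma.$$
If $q_1\le0.6\sigma$, then $I_+(z_1,r-1)\le(0.6\sigma)^2/(2\cdot1.4\sigma)<0.13\sigma$, a contradiction. So $q_1>0.6\sigma$ and $g(q_1)>0.48\sigma-2.2>\sigma/4>z_f-r$.

The functions $g$, $q_1(r)$ and $\Omega_1/\Omega_0$ are analytic, and they are non-constant by the asymptotics above. The ratio $\lambda_-/\lambda_+$ is strictly monotone in $r-z$. This gives the second statement. $\Box$

Fix a non-exceptional value $r_0$. Let $p=(r,b)$ range over the rectangle $|r-r_0|\le\delta'$, $|b/b_0-1|\le\delta'$, where $\delta'$ is arbitrarily small and fixed. Below, $o(1)$ refers to $b_0\to0$ and is uniform in $p$. To prove Theorem~\ref{main}, it suffices to verify the conditions of Theorem~\ref{criterion} in this rectangle for all small $b_0$.

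\subsection{Two loops of the separatrix}

Apply Takens' theorem, with a large $k$, at the four points $z_0,z_1,G_0,G_1$ of the axis. Near $z_j$ we obtain
$$\dot\zeta=-b\zeta,\qquad \dot u=\hat\lambda_+(\zeta,p)u,\qquad \dot\eta=\hat\lambda_-(\zeta,p)\eta,$$
with $\hat\lambda_\pm=\lambda_\pm$ at $b=0$. Near $G_j$ we obtain $\dot\zeta=-b\zeta$, $\dot W=J(\zeta)W$, with $W=w+O(|w|^2)$. In each chart we may assume that the hyperbolic variables vanish on the axis and that $\zeta=z$ there. Indeed, the axis is an invariant graph over the central variables, and subtracting it preserves the linear equations.

Let $\delta>0$ be small and fixed. In the chart at $O$ take $\Sigma=\{u=\delta\}$, with coordinates $(\zeta,\eta)$, so that $M_+=(0,0)$. Take $\Pi=\{\zeta=\delta\}$, with coordinates $(u,v)$, where $v=\eta$. The conditions of Theorem~\ref{criterion} do not depend on this choice of sections. The vector $e$ is parallel to $\partial_\zeta$.

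\begin{lem}\label{loops}
There are continuous functions $\theta_j(p)$ with $b\theta_j=\Omega_j(r)+o(1)$, $j=0,1$, and non-zero continuous functions $k_0(r),k_1(r),k_2(r)$, with the following property. Let $Z$ be bounded and let $\sin(\theta_0+k_0Z)$ be positive and bounded away from zero. Then the orbit of $(bZ,0)\in\Sigma$ lies in $W^s(O)$ if $\vartheta(Z)\in\pi\mathbb Z$, where $\vartheta$ is continuous in $p$ and
\begin{equation}\label{phase}
\vartheta(Z)=\theta_1+k_1\xi(Z)+o(1),\qquad \xi(Z)=k_2Z+\log\sin(\theta_0+k_0Z),
\end{equation}
in the $C^2$ norm.
\end{lem}

{\bf Proof.} We begin with the motion near the axis. Let $\mathcal M(z',z'')$ be the fundamental matrix of $\dot w=J(z)w$, $\dot z=-bz$, from the level $z''$ down to the level $z'\ge\delta$. Freezing the coefficients on time intervals of a large fixed length gives
\begin{equation}\label{wkb}
\|\mathcal M\|\le e^{(I_++o(1))/b},\qquad \|\mathcal M^{-1}\|\le e^{(-I_-+o(1))/b}.
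\end{equation}
It also shows that each solution turns through the angle $b^{-1}(\int\omega\,dz/z+o(1))$.

Let $z'=z_j+\delta$. In backward time the direction $\partial_\eta$ follows the eigendirection of $\lambda_-$, which is attracting, until it comes close to $z_f$. From there on ${\rm Re}\,\lambda_+$ and ${\rm Re}\,\lambda_-$ nearly agree. Hence $|\mathcal M^{-1}\partial_\eta|=e^{(-I_-+o(1))/b}$. Since $\det\mathcal M=e^{(I_++I_-)/b}$, the functional $u\circ\mathcal M$ has norm $e^{(I_++o(1))/b}$. Its kernel is spanned by $\mathcal M^{-1}\partial_\eta$.

Suppose that (\ref{wkb}) keeps a solution below $e^{-c/b}$ between two levels, in forward or in backward time. Take $z$ as the independent variable in (\ref{lor}). The nonlinear term then multiplies the right-hand side by $1+O(e^{-2c/b}/b)$. By variation of constants, the true transition differs from the linear one by at most $e^{-c/b}$ times the bound given by (\ref{wkb}). This holds also for complex $w$, so the same is true of the rescaled derivatives. Passing to the charts adds errors of the same kind.

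Now follow the orbit of $(bZ,0)$. After a fixed time it is in the chart at $G_0$, with $W\neq0$ and $\zeta=\zeta^0+bG'(0)Z+o(b)$. Here $\zeta^0=G_0+o(1)$ corresponds to $Z=0$. The time needed to reach the level $\zeta^0$ is $\varkappa Z+o(1)$, where $\varkappa=G'(0)/G_0$. So on this level
$$W(Z)=e^{\varkappa ZJ(G_0)}W(0)+o(1).$$
Measure angles in coordinates where $J(G_0)$ is a similarity. Let $\theta_0$ be the angle from $\mathcal M^{-1}(z_1+\delta,\zeta^0)\partial_\eta$ to $W(0)$, lifted continuously along the backward linear flow. Then $b\theta_0=\Omega_0+o(1)$.

We have $I_+(z,G_0)<0$ for $z_1<z<G_0$. So the orbit is exponentially close to the axis between the charts at $G_0$ and $z_1$. Adding $\pi$ to $\theta_0$ if necessary, we find on the level $\zeta=z_1+\delta$ that
$$u=Q\,(e^{\xi(Z)}+o(1)),\qquad b\log Q=I_+(z_1+\delta,G_0)+o(1),$$
where $Q$ does not depend on $Z$, $k_0=\omega(G_0)\varkappa$ and $k_2=-(\sigma+1)\varkappa/2$. The coordinate $\eta$ is exponentially small, together with its derivatives in $Z$.

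The orbit reaches $u=\delta$ at the level $\zeta$ given by $\int_\zeta^{z_1+\delta}\hat\lambda_+d\zeta/\zeta=b\log(\delta/u)$. Thus
$$\zeta=\zeta^1+b\,\frac{z_1}{\lambda_+(z_1)}\,\xi(Z)+o(b),$$
where $\zeta^1=z_1+o(1)$ does not depend on $Z$. The second loop is treated in the same way as the first. On a reference level near $G_1$, the polar angle of $W$ is ${\rm const}+k_1\xi(Z)+o(1)$, with
$$k_1=\frac{\omega(G_1)\,G'(z_1)\,z_1}{G_1\lambda_+(z_1)}.$$

Finally, carry the line $u=0$ of $\Pi$ backwards to this reference level. By the estimates above, $W^s(O)$ meets this level, for bounded $W$, in a curve through $W=0$ which is exponentially $C^3$-close to the line spanned by $\mathcal M^{-1}\partial_\eta$. Straighten the curve by a near-identity map, and let $\vartheta$ be the polar angle measured from it. Lifting the angle along the backward linear flow gives (\ref{phase}), with $b\theta_1=\Omega_1+o(1)$. $\Box$

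On one arch of the sine, $\xi$ is strictly concave and tends to $-\infty$ at both ends. A change of $\theta_0$ translates its graph. So there is a value $\theta_0^*(r)$ for which the maximum is at a point $Z_c>0$ and $|k_1|(\xi(Z_c)-\xi(0))=\pi$. Let $Z_+>Z_c$ be the point where $\xi(Z_+)=\xi(0)$. For $\theta_0$ near $\theta_0^*$ mod $2\pi$, let $\vartheta_c$ be the critical value of $\vartheta$ near $Z_c$.

\begin{lem}\label{cover}
There is $c>0$ such that, for each small $b_0$, there are integers $m$ and $m'=m\pm1$ and a compact set $\mathcal K$ of parameter values with the following property. The map $\Lambda=(\vartheta(0)-m'\pi,\ \vartheta_c-m\pi)$ is continuous on $\mathcal K$, and the equation $\Lambda(p)=d(p)$ has a solution for every continuous $d:\mathcal K\to[-c,c]^2$.
\end{lem}

{\bf Proof.} By (\ref{phase}), for any integers $n,m$ and a suitable $m'=m\pm1$,
$$\Lambda=\Lambda_r(\theta_0-\theta_0^*-2\pi n,\ \theta_1-\theta_1^*-\pi m)+o(1).$$
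Here $\theta_1^*(r)=-k_1\xi(Z_c)$ is evaluated at $\theta_0=\theta_0^*$. The map $\Lambda_r$ is a local diffeomorphism fixing $0$, because $\xi'(0)\ne0$. Let $\mathcal K$ be the set where both arguments of $\Lambda_r$ have modulus at most a small constant $c'$. Take $(2\pi n,\pi m)$ within a bounded distance of $(\Omega_0,\Omega_1)(r_0)/b_0$.

For small $c$, the equation $\Lambda=d$ says that the two arguments equal a continuous function with values in $[-c',c']^2$. Extend this function to the whole rectangle by Tietze's theorem; any solution then lies in $\mathcal K$ automatically. After multiplication by $b_0$, the equation is an $o(1)$-perturbation of
$$(b_0/b)\,(\Omega_0,\Omega_1)(r)=(\Omega_0,\Omega_1)(r_0).$$
By Lemma~\ref{limit}, this has a non-degenerate solution at the centre of the rectangle. Degree theory finishes the proof. $\Box$

\subsection{The saddle-node}

Put $\varepsilon=b^{1/\nu}$ and $\kappa=|\lambda_-(0)|/\lambda_+(0)>1$. Write $\alpha\lesssim\varepsilon^k$ for $|\alpha|\le\varepsilon^{k-o(1)}$, and $\alpha\approx\varepsilon^k$ for $|\alpha|=\varepsilon^{k+o(1)}$. Note that $e^{O(1/b)}\approx1$. Hence, by Gronwall's inequality, a transition which takes time $O(1/b)$ is defined on a neighbourhood of size $\approx1$, and it and its inverse have $C^4$ norms $\lesssim1$.

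Let $\mathcal K'\subset\mathcal K$ be the set where $|\Lambda|\le\varepsilon^{1/2}$. For $p\in\mathcal K'$, let $\zeta_+$ be the point near $bZ_+$ where $\vartheta=m'\pi$. The two loops define a map $(u,v)=(\phi,\psi)(\zeta,\eta)$ from $\Sigma$ to $\Pi$ near three points of the line $\eta=0$: the points $\zeta=0$, $\zeta=\zeta_+$, and the critical point of $\vartheta$. Near each of them, $\phi$ and $\vartheta$ mod $\pi$ are defining functions of the same curve $W^s(O)\cap\Sigma$, with gradients $\approx1$. Their ratio is therefore $\approx1$, with derivatives $\lesssim1$.

It follows that $\phi_\zeta\approx1$ at $0$ and at $\zeta_+$. It also follows that $\phi(\cdot,0)$ has a critical point $\zeta_c=b(Z_c+o(1))$, at which
$$\phi_{\zeta\zeta}\approx1,\qquad \phi/(\vartheta_c-m\pi)\approx1,\qquad \phi_\eta\approx\psi_\zeta\approx1.$$
The last relation holds because the Jacobian is $\approx1$. The numbers $\psi_0=\psi(0,0)$ and $\psi_c=\psi(\zeta_c,0)$ are $\approx1$. They have opposite signs, since $m'=m\pm1$.

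We work modulo the symmetry, which does not affect the conditions of Theorem~\ref{criterion}; the orbit $L$ may then be a symmetric one. Composing the transition with $R$ changes the signs of $\phi$ and $\psi$. So we may assume that
\begin{equation}\label{sign}
\psi_c\,\phi_\eta\,\phi_{\zeta\zeta}>0\quad\mbox{at }(\zeta_c,0).
\end{equation}
This choice is locally constant on $\mathcal K'$.

The local map from $\Pi$ to $\Sigma$ is $\zeta=P(u)$, $\eta=vK(u)$, where
$$\int_{P}^\delta\hat\lambda_+\frac{d\zeta}\zeta=b\log\frac\delta u,\qquad b\log K=\int_P^\delta\hat\lambda_-\frac{d\zeta}\zeta.$$
Thus $u=P^{1/\nu}e^{O(1/b)}$ and $K=u^\kappa e^{O(1/b)}$. Also $uP'/P\approx1$, and the derivatives of $\log P$ and $\log K$ with respect to $\log u$ are $\lesssim1$. Let $\mathcal P$ be the resulting return map to $\Sigma$.

\medskip\noindent{\em Rescaling.} Put $u_c=P^{-1}(\zeta_c)\approx\varepsilon$ and $\eta_c=\psi_cK(u_c)\approx\varepsilon^\kappa$. Introduce $X,Y$ by
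$$\zeta=\zeta_c+\ell_1X,\qquad \eta=\eta_c+\ell_2Y,$$
$$\ell_1=\frac2{P'(u_c)\phi_{\zeta\zeta}}\approx\varepsilon,\qquad \ell_2=\frac{\ell_1}{P'(u_c)\phi_\eta}\approx\varepsilon^2,$$
and put $a=P'(u_c)(\phi(\zeta_c,\eta_c)-u_c)/\ell_1$. For $a\in[0,1]$, Taylor's formula shows that on bounded sets $\mathcal P$ has the form
\begin{equation}\label{henon}
(\bar X,\bar Y)=(a+X^2+Y,\ 0)+O(\varepsilon^c)\quad\mbox{in }C^3,
\end{equation}
for some $c>0$. The minimum of $\bar X-X$ on the curve $\bar Y=Y$ is a continuous function $\epsilon(p)=a-1/4+o(1)$. It has the same sign as the function $\epsilon$ of \S\ref{crit}. When it vanishes, there is a non-degenerate saddle-node $L$ at $X=1/2+o(1)$. We study the flow at such parameter values.

\medskip\noindent{\em Flat arcs.} Call a graph $\eta(\zeta)$ {\em flat} if $\eta,\eta'\lesssim\varepsilon^\kappa$ and $\eta''\lesssim\varepsilon^{\kappa-1}$. Consider an arc with $|\eta'|,|\eta''|\le1$ along which $0<\phi\lesssim\varepsilon$ and $|d\phi/d\zeta|\ge\varepsilon^{1+o(1)}$. Its image in $\Pi$ is a graph $v(u)$ with $uv'\lesssim1$ and $u^2v''\lesssim\varepsilon^{-1}$. Since $K/P^2\lesssim\varepsilon^\kappa$, its image by $\mathcal P$ is flat.

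\medskip\noindent{\em Connection to the saddle.} By (\ref{henon}), a short initial arc of $W^u(L)$ has $|\eta'|,|\eta''|\le1$, so its image is flat. On a flat arc issuing from $L$ towards $X>1/2$ we have
$$d\phi/d\zeta=\phi_{\zeta\zeta}(\zeta-\zeta_c)(1+o(1)),\qquad \bar X>X.$$
So the iterates of this arc remain flat, and they grow as long as $0<\phi\lesssim\varepsilon$ on them. If $\phi_{\zeta\zeta}<0$, the arc reaches $\phi=0$ at $|\zeta-\zeta_c|\approx\varepsilon^{1/2}$. If $\phi_{\zeta\zeta}>0$, the arc reaches $\phi=P^{-1}(2\zeta_+)\approx\varepsilon$, and its next image crosses $\phi=0$ near $\zeta_+$.

In both cases $W^u(L)$ crosses $W^s(O)$ transversely, as required. The image of the crossing arc is a flat arc $\gamma_0\subset W^u(L)$ over $0<\zeta<\zeta_c/2$. It ends at $M_+$ and is tangent to $e$ there. Extend $\gamma_0$ to $\zeta\le0$ by the line $\eta=0$; the result is a $C^2$ curve.

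\medskip\noindent{\em Homoclinic orbits.} Near $\zeta=0$ we have $d\phi/d\zeta\approx1$ on $\gamma_0$. Hence $\mathcal P\gamma_0$ contains a flat arc over $|X|\le\varepsilon^{-1/2}$. It passes through the point $(0,-Y_0)$, where
$$Y_0=(1+o(1))(\psi_c-\psi_0)K(u_c)/\ell_2\approx\varepsilon^{\kappa-2}.$$
By (\ref{sign}), $Y_0>0$. If $\kappa<2$, this arc is far from $L$, and we bring it closer as follows.

Suppose a flat arc over $|X|\le2\sqrt{Y_n}$ passes through $(0,-Y_n)$, where $Y_n>0$, $Y_n\approx\varepsilon^{e_n}$ and $\kappa-2\le e_n<0$. On it $dY/dX\lesssim\varepsilon^{\kappa-1}$, so Taylor's formula gives $\bar X=X^2-Y_n+o(Y_n)$. The pieces near $X=\pm\sqrt{Y_n}$ are mapped onto flat arcs over $|\bar X|\le Y_n/2$. At $\bar X=0$ we have $\phi=u_c$, and hence
$$\bar Y=(\psi-\psi_c)K(u_c)/\ell_2=\pm\beta\sqrt{Y_n}\,(1+o(1)),\qquad \beta=\psi_\zeta\ell_1K(u_c)/\ell_2\approx\varepsilon^{\kappa-1}.$$
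We keep the arc with $\bar Y<0$. Thus $e_{n+1}=\kappa-1+e_n/2$, that is, $e_n=2(\kappa-1)-2^{-n}\kappa$. These numbers do not vanish, because $\kappa(r_0)$ is irrational and $\delta'$ is small. After a bounded number of steps $e_n>0$.

In all cases, an iterate of $\gamma_0$ contains an arc $\gamma$ over $|X|\le1$ on which $Y=o(1)$ in $C^2$. By (\ref{henon}), $\mathcal P\gamma$ is $C^2$-close to the folded segment $X\mapsto(1/4+X^2,0)$. Near the segment $\{Y=0,\ 1/8\le X\le1/2\}$, the strong stable leaves are graphs $X(Y)$ of bounded slope and curvature, since (\ref{henon}) preserves such bounds under pull-back. Hence every critical point of $\Phi|_\gamma$ has $X=o(1)$ and is a non-degenerate minimum.

So $\Phi|_\gamma$ has exactly one critical point. On each side of it, $\Phi$ increases to $+\infty$, and $\gamma$ then crosses $W^{ss}(L)$ transversely. There are two points of $\gamma$ where $\Phi$ exceeds its minimum by $1$. Let $\zeta_\star(p)$ be the smaller of the $\zeta$-coordinates of their preimages in $\gamma_0$. It is continuous on $\mathcal K'\cap\{\epsilon=0\}$.

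If $\zeta_\star=0$, then the tangency and one of the transverse crossings come from the part $\zeta>0$ of $\gamma_0$, so they belong to $W^u(L)$. Also $M_+$ is in the basin, $d\Phi(e)\ne0$, and $s(p)=0$. At nearby parameter values with $\epsilon=0$ and $\zeta_\star\ne0$, we have $s(p)\ne0$.

\medskip\noindent{\em Choice of the parameters.} Let $\epsilon_0\ge0$ be small and let $|\zeta_0|\le\varepsilon$. The equation $\epsilon=\epsilon_0$ reads $a=1/4+\epsilon_0+o(1)$. Extend the $o(1)$ term continuously from $\{0\le a\le1\}$ to $\mathcal K'$. By the definition of $a$, the equation becomes $\vartheta_c-m\pi=d_2(p)$, where $d_2\lesssim\varepsilon$ is continuous.

On $\mathcal K'\cap\{\epsilon=0\}$, the equation $\zeta_\star=\zeta_0$ is equivalent to $\vartheta(0)-m'\pi=d_1(p)$, where
$$d_1=\vartheta(0)-m'\pi+b^{-1}\vartheta'(0)(\zeta_\star-\zeta_0).$$
Here $d_1\lesssim\varepsilon$, because $\vartheta(\zeta_\star/b)-m'\pi\lesssim\varepsilon$ and $\zeta_\star\lesssim\varepsilon^{1/2}$. Extend $d_1$ and $d_2$ continuously to $\mathcal K$, keeping $|d_j|\le\varepsilon^{3/4}$. By Lemma~\ref{cover}, the equation $\Lambda=(d_1,d_2)$ has a solution. It lies in $\mathcal K'$ and has $\epsilon=\epsilon_0$.

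Let $\epsilon_0\downarrow0$ with $d_1$ fixed. By compactness we get a point where $\epsilon=0$ and $\zeta_\star=\zeta_0$, and which is a limit of points with $\epsilon>0$. Now let $\zeta_0\to0$ through non-zero values. A subsequence gives $p_i\to p_*$ satisfying all four conditions of Theorem~\ref{criterion}. Since $\nu<\nu_0$ for small $b_0$, Theorem~\ref{main} follows. $\Box$

\section{Strongly contracting passages in circle maps}\label{tower}

It remains to prove Theorem~\ref{flat}. We will construct maps close to $x^2+a$ with $a$ near $1/4$, each equipped with a branch that returns escaping orbits. Passage through the saddle-node channel reproduces this situation on a smaller scale.

Let $\mathcal D=\{|x|<10\}$ and $U=\{|x-3/2|<6/5\}$. Fix small constants $\delta_0\gg\delta_1\gg\delta_2\gg\delta_3$, each chosen after the preceding ones, and put $\Delta=\{|a-1/4|<\delta_1\}$. A prime denotes the derivative in the phase variable.

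A {\em core} is a pair of holomorphic functions $f,g$ on $\mathcal D\times\Delta$ such that
$$f=a+x^2(1+\phi),\quad |\phi|\le\delta_2,\qquad |g'|\le\delta_3,\quad |g-y_*|\le\delta_0/2,$$
where $y_*\in[1,2]$ and $g$ is univalent in $x$. We put $V=\{|y-y_*|<\delta_0\}$. The map $f$ will be a forward branch of the dynamics and $g$ an inverse branch. A core is {\em real} if $f,g$ are real on real arguments and $g'>0$. Its {\em complexity} is at most $E$ if $|g'(0,a)|\ge1/E$ on $\Delta$.

A {\em deformation} is a family of cores with a common $y_*$, holomorphic in a parameter $z$ from the unit ball of a complexified Banach space, and real for real $z$.

Every disc $\mathcal D$ below is an affine chart on the outgoing circle. Every new map is obtained from earlier ones, at a common parameter value, by composition, inversion, affine rescaling, or passage to a limit. By a diagonal argument, all the forward maps constructed at a given real parameter value form a realisable list. We will not repeat this.

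\subsection{Passage through the channel}

Let $a_*=1/4+O(\delta_2)$ be the value at which $f$ has a parabolic fixed point $x_*$. We write $f^{-1}$ for the branch close to $\sqrt{x-a}$.

\begin{lem}\label{passage}
There is an absolute constant $\rho_0\gg\delta_0$ with the following property. For all large $T$, and for $T=\infty$, there are holomorphic functions $a_T(\tau)$ and $\ell_T(y,\tau)$, defined for $|\tau|,|y-y_*|<\rho_0$ and depending holomorphically on $f$, such that:
\begin{itemize}
\item[\rm(i)] For finite $T$, $\ell_T=f^{-T}$ at $a=a_T(\tau)$, and $a_T=a_*+k(T-\tau-\tau_*)^{-2}+O(T^{-4})$. Here $k$ is close to $\pi^2$ and $\tau_*$ is a real constant. Also $a_\infty=a_*$.
\item[\rm(ii)] $\ell_T\to\ell_\infty$ and $|\ell_{T+1}-\ell_T|=O(T^{-3})$.
\item[\rm(iii)] For $f=a+x^2$ we have $\ell_\infty(y_*,0)=1/4$ and $\partial_y\ell_\infty>0>\partial_\tau\ell_\infty$.
\item[\rm(iv)] For $y\in V$, large $n$ and $|a-a_*|\le n^{-3}$, we have $f^{-n}(y)=x_*+O(1/n)$ and $|(f^{-n})'|\asymp n^{-2}$. For real data, $-\partial_af^{-n}\asymp n$. At $a=a_*$ we have $(f^{-n})'(y)=\varphi(y)n^{-2}(1+O(n^{-1}\log n))$, where $|\varphi|\asymp1$.
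\end{itemize}
\end{lem}

{\bf Proof.} By the Weierstrass preparation theorem, in a shifted coordinate $X$ we have $f=X+Qu$. Here $Q=X^2+\epsilon$, the function $u(X,\epsilon)$ is close to $1$, and $\epsilon$ is a holomorphic parameter replacing $a-a_*$. For a holomorphic function $B(X,\epsilon)$,
$$\int_X^{f(X)}\frac{B\,dX}Q=\int_0^1\frac{B(X+\theta Qu)\,u\,d\theta}{1+2\theta Xu+\theta^2Qu^2}.$$
The right side is $B$ times a unit, plus $O(Q)$. If $B=QB_1$, it is $QuB_1+O(Q^2)$. So we can choose $B$ near $X=\epsilon=0$ so that the right side is $1+\mathcal E$, with $\mathcal E=O(Q^2)$. After rescaling $X$ and $\epsilon$, we may assume that $B=1+B_2(\epsilon)X+QB_3$.

The primitive $\mathsf t=\int B\,dX/Q$ then equals $\mathsf t_\pm(X,\epsilon)\pm\pi/(2\sqrt\epsilon)$ for $X$ near the positive and negative real axis respectively. The functions $\mathsf t_\pm$ are holomorphic in $\epsilon$ near $0$ for fixed $X\ne0$. Define $a_T$ by $\pi/\sqrt\epsilon=T-\tau-\tau_*$. This gives (i).

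Consider the forward orbit of a point $x$ near $1/4$ and the backward orbit of a point $y$ near $y_*$. We discard a bounded number of initial steps. In the coordinate $\epsilon^{-1/2}\arctan(X/\sqrt\epsilon)$ the map is close to the unit shift. Hence $|Q|=O(j^{-2})$ at the $j$-th point of either orbit, for $j\le T/2+1$, and both orbits end in the middle of the channel, where $\mathsf t$ is univalent (compare \cite[Proposition 2.1]{BSU}). So $f^T(x)=y$ takes the form
$$\Big[\mathsf t_+(y)-\sum_j\mathcal E(f^{-j}y)\Big]-\Big[\mathsf t_-(x)+\sum_j\mathcal E(f^jx)\Big]=\tau+\tau_*,$$
where each sum has about $T/2$ terms.

The $j$-th term is holomorphic and $O(j^{-4})$ on the disc $|\epsilon|<c/j^2$. Indeed, for such $\epsilon$, the quantity $1/X$ changes by nearly $1$ at each of the first $j$ steps. Thus the $\epsilon$-derivative of this term is $O(j^{-2})$, which is summable. The terms with $j\ge cT$ add up to $O(T^{-3})$. When $T$ increases by $1$, $\epsilon$ changes by $O(T^{-3})$, and therefore so do both brackets. The brackets converge to the Fatou coordinates of $f$ at $a_*$, whose derivatives at $y_*$ and $1/4$ are non-zero, and positive for real $f$. Solving for $x$ gives (ii), and a suitable $\tau_*$ gives (iii).

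For (iv), the points $y_j=f^{-j}y$ satisfy $1/X_j=j+O(\log j)$ for $j\le n$. Differentiating $\mathsf t(y_n)=\mathsf t(y)-n-\sum\mathcal E(y_j)$ in $y$ gives the estimates for $(f^{-n})'$. Finally,
$$-\partial_ay_n=\sum_{j=1}^n\frac{\partial_af(y_j)}{(f^{n-j+1})'(y_n)}\asymp\sum_{j=1}^n\frac{j^2}{n^2}\asymp n.\qquad\Box$$

\subsection{Renormalisation}

\begin{lem}\label{window}
Let $F=v(\tau)+x^2\psi(x,\tau)$, $P(x,\tau)$ and $g(x,\tau)$ be holomorphic for $|\tau-\tau_0|<1/C_1$. Assume:
\begin{itemize}
\item $|\psi|^{\pm1}\le C_1$ for $|x|<1/C_1$, and $|v|,|P|\le C_1$;
\item $P$ and $g$ are univalent in $x\in\mathcal D$, with $g(\mathcal D)\subset U$ and $|g'|\le\delta_3$;
\item $P(0,\tau)-v(\tau)$ vanishes at $\tau_0$, with derivative of modulus at least $1/C_1$.
\end{itemize}
Put $\varkappa=P'(0,\tau_0)/\psi(0,\tau_0)$. Suppose the data are real, $\varkappa>0$ is small enough in terms of $C_1,\delta_0,\delta_1,\delta_2$, and $g'>0$. Then there are an integer $m$ and a change of parameter $\tau=\tau(\hat a)=\tau_0+O(\varkappa^2)$ such that the maps
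$$\hat f(x)=\varkappa^{-1}P^{-1}F(\varkappa x),\qquad \hat g(x)=\chi(g(\varkappa x)),\qquad\mbox{where }\chi=\varkappa^{-1}(F^{-1}P)^m,$$
form a real core with parameter $\hat a$. The map $\chi$ is univalent and increasing on $U$, takes $U$ within $\delta_0/2$ of $\hat y_*$, and has $|\chi'|\asymp1/\log(1/|\varkappa|)$. The map $\iota(x)=P(\varkappa x)$ satisfies $\iota(\hat a)=v$ and $|\iota'|\asymp|\varkappa|^2$.

If the data depend holomorphically on $z$, with the same bounds, then the construction with the same $m$ gives a deformation for $|z|<c$.
\end{lem}

{\bf Proof.} The real part of $\log P'$ is bounded above. By the Harnack inequality, $P'$ changes by a factor $1+O(|\varkappa|^2\log|\varkappa|)$ over $|\tau-\tau_0|=O(|\varkappa|^2)$. By the Koebe theorem,
\begin{gather*}
\hat a:=\hat f(0)=\frac{v(\tau)-P(0,\tau)}{\varkappa P'(0,\tau_0)}\,(1+O(\varkappa)),\\
\hat f(x)=\hat a+x^2(1+O(\varkappa)).
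\end{gather*}
This gives the change of parameter and the statements on $\hat f$ and $\iota$.

Put $X_j=\varkappa^{-1}(F^{-1}P)^j(y)$ for $y\in U$, taking positive square roots for real data. Then $X_0=y/\varkappa$ and $\log X_1=\frac12\log X_0+O(1)$. For $j\ge1$,
$$\log X_{j+1}=\tfrac12\log X_j+\tfrac12\log(1-\hat a/X_j)+O(|\varkappa|^{1/2}).$$
Take the orbit with $z=0$, $y=1$, $\hat a=1/4$. Let $m$ be the first index at which $X_m\le2$, and put $\hat y_*=X_m\in[1,2]$. Then $2^m\asymp\log(1/\varkappa)$.

In the variable $\log X$, the $j$-th step has derivative $\frac12(1+O(1/X_j)+O(|\varkappa|^{1/2}))$, of modulus less than $0.6$, and $\sum1/|X_j|$ is bounded. Hence $|\chi'|\asymp2^{-m}$. By the Harnack inequality, $\log\varkappa(z)=(1+O(|z|))\log\varkappa(0)$. Comparing an arbitrary orbit with the chosen one, we get
$$|X_m-\hat y_*|\le C(|z|+\delta_1)+o(1)\quad\mbox{as }\varkappa\to0.$$
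This is less than $\delta_0/2$. The map $\chi$ is an inverse branch, so it is univalent. The bounds on $\hat g$ follow. $\Box$

Let $(f,g)$ be a core, and put $\mathbf d_T=(a_T,\ell_T)$. Let $\mathbf d=(a(\tau),\ell(y,\tau))$ be any pair of holomorphic functions within $\delta_1/10$ of $\mathbf d_\infty$ in the supremum norm. By Lemma~\ref{passage}(iii), Lemma~\ref{window} applies to
$$F=f(x,a(\tau)),\qquad P=\ell(g(x,a(\tau)),\tau),\qquad g=g(x,a(\tau)),$$
with uniform constants and $|\varkappa|\asymp|g'(0)|$. We call the result the {\em renormalisation by $\mathbf d$}. It raises the complexity from $E$ to at most $E^4$. Only the pairs $\mathbf d_T$ describe the actual dynamics; the other pairs serve for Cauchy estimates.

In the renormalisation by $\mathbf d_\infty$, the old parameter equals $a_*$ for all values of the new one. We say that the old parameter is {\em frozen}.

\subsection{Accurate connections}

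The next lemma sends a point at a small distance $s$ from the critical value to a prescribed target $t$. The error is an arbitrarily high power of $s$, while the expansion is at most a fixed power of $1/s$. In exponents, $O(1)$ denotes a constant depending only on $K$. Put $A_K=\frac13(5/4)^K$.

\begin{lem}\label{connect}
For each $K\ge0$ there are $L_K\geq1$ and $c_K>0$ with the following property. Let $E$ be large and $E^{L_K}\le M\le e^E$. Let $(f,g)$ be a deformation of complexity at most $E$. Let $t:\Delta\to V$ and $s:\Delta\to\mathbb C$ be real holomorphic functions with $E^{-1}\le M|s|\le E$. Then the following objects can be constructed from $(f,g)$, holomorphically in $|z|<c_K$.
\begin{itemize}
\item[\rm(a)] A value $a=a(z)$ with $|a-1/4|<\delta_1/2$, and a univalent inverse branch $y\mapsto a+S(y,z)$ on $V$, with $M^{-1}E^{-O(1)}\le|S|<1$. For real $y,z$, both $S$ and $S'$ have the sign of $s$, and $S'/S\ge E^{-O(1)}$. At $z=0$,
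\begin{equation}\label{mis}
\big|\log\big(S(t(a))/s(a)\big)\big|\le M^{-A_K}.
\end{equation}
\item[\rm(b)] A new core $(\hat f,\hat g)$, with parameter $\hat a$, for which the old parameter is frozen at $a(z)$.
\item[\rm(c)] Increasing univalent inverse branches $\mathcal I:\mathcal D\to\mathcal D$, from the new disc to the old one, and $\mathcal O:V\to\hat V$, from the old disc to the new one. They satisfy $\mathcal I(\hat a)=a(z)$ and $|\mathcal O-\hat y_*|\le\delta_0/2$. The numbers $|\hat g'(0)|$, $|\mathcal I'|$, $|\mathcal O'|$ lie between $M^{-8}E^{-O(1)}$ and $1$.
\end{itemize}
\end{lem}

{\bf Proof.} We take $L_K$ so large that each factor $E^{O(1)}$ below is less than $M^{1/100}$.

{\em The case $K=0$.} Put $a=a_*$. Apply Lemma~\ref{window} with $F=f$, with the given $g$, and with
$$P=\ell_\infty(g\circ f^{-n}\circ g,\ \tau).$$
Renormalise the resulting core by its own $\mathbf d_\infty$. This freezes $\tau$. Let $\mathcal I$ and $\mathcal O$ be the compositions of the two maps $\iota$ and of the two maps $\chi$, respectively.

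Let $f_\pm^{-1}$ be the branch close to $\pm\sqrt{y-a}$, where $\pm$ is the sign of $s$. Put
$$S(y)=P(f_\pm^{-1}(y))-a_*.$$
The value $a_*$ is the image under $P$ of a point of size $O(\varkappa)$. So, by the Koebe theorem, $|S|\asymp|S'|\asymp|\varkappa|$, and the signs are as stated.

As $n\to\infty$, both $g\circ f^{-n}\circ g$ and the frozen value of $\tau$ converge at the rate $O(1/n)$. By Lemma~\ref{passage}(iv), at $z=0$,
$$S(t(a_*))=k\,n^{-2}\,(1+O(n^{-1}\log n)),\qquad cE^{-2}\le|k|\le C,$$
where $k$ does not depend on $n$ and has the sign of $s$. Take the integer $n$ nearest to $(k/s(a_*))^{1/2}$. Then $n=M^{1/2}E^{\pm O(1)}$, and (\ref{mis}) holds with $A_0=1/3$. Also $|\varkappa|\ge M^{-1}E^{-O(1)}$. The first new core has complexity at most $M^2$, and the second at most $M^8$. This gives the bounds in (a) and (c).

{\em The step from $K-1$ to $K$.} Put $A=A_{K-1}$ and $T_*=\lfloor M^{0.45A}\rfloor$. Put $n=\lfloor E^l\rfloor$, where $l=l(K)$ is chosen below. Then $T_*\gg n^2$.

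Renormalise by $\mathbf d=\mathbf d_{T_*}(z)+\mathbf b$, where $\mathbf b$ ranges over a small fixed ball. After rescaling, this gives a deformation with parameter $(z,\mathbf b)$ and complexity at most $E^4$. Denote its core parameter by $a_1$. At $(z,\mathbf b)=0$, with $a=a_{T_*}(\tau(a_1))$, define
$$t_1(a_1)=\chi\big(f^{-n}(t(a))\big),\qquad s_1(a_1)=\iota^{-1}(a+s(a))-a_1.$$
Since $|s_1|\asymp|s|/|\varkappa|^2$, the induction hypothesis applies to $t_1,s_1$, with $E^4$ in place of $E$ and the same $M$. It gives $a_1(z,\mathbf b)$, $S_1$, $\mathcal I_1$, $\mathcal O_1$ and a final core.

Let $\tau(z,\mathbf b)$ and $a(z,\mathbf b)$ be the corresponding values of $\tau$ and $a$. For $y\in U$ put
$$\tilde S(y;z,\mathbf b)=\iota\big(a_1+S_1(\chi(y))\big)-a.$$
This function is holomorphic in all variables, and $M^{-2}\le|\tilde S|<1$. Hence the derivative of $\log\tilde S$ in $\mathbf b$ is $O(\log M)=O(E)$, and the same is true of $\log s(a)$. The derivative of $\tau$ in $\mathbf b$ is $O(1)$. For real arguments with $y$ near $x_*$,
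$$E^{-l'}\le\tilde S'/\tilde S\le C,$$
where $l'$ depends only on $K$, and not on $n$. The upper bound is Koebe's. We take $l=l'+2$.

For an integer $T\in[T_*/2,2T_*]$, substitute $\mathbf b=\mathbf d_T(z)-\mathbf d_{T_*}(z)$, which is $O(T_*^{-2})$. All the maps then describe the actual dynamics. Put
$$S_T(y)=\tilde S(f^{-n}(y)),\qquad \mathcal F(T)=\log\big(S_T(t(a))/s(a)\big)\big|_{z=0}.$$
By the induction hypothesis, $|\mathcal F(T_*)|\le CM^{-A}$.

Let $T$ increase by $1$. By Lemma~\ref{passage}, $\mathbf b$ and hence $\tau$ change by $O(T^{-3})$. Then, by part (i) of that lemma, $a=a_T(\tau)$ decreases by an amount $\asymp T^{-3}$. By part (iv), the point $f^{-n}(t(a))$ moves to the right by an amount $\asymp nT^{-3}$. Its contribution to the change of $\mathcal F$ lies between $cE^2T^{-3}$ and $CnT^{-3}$. All other contributions are $O(ET^{-3})$. Therefore
$$T^{-3}\le\mathcal F(T+1)-\mathcal F(T)\le E^{O(1)}T^{-3}.$$

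On each side of $T_*$, the function $\mathcal F$ thus varies by at least $cT_*^{-2}\geq cM^{-0.9A}$, which is much larger than $|\mathcal F(T_*)|$. So it changes sign, and for some $T$,
$$|\mathcal F(T)|\le E^{O(1)}M^{-1.35A}\le M^{-1.25A}=M^{-A_K}.$$
Fix this $T$. Put $S=S_T$, $\mathcal I=\iota\circ\mathcal I_1$ and $\mathcal O=\mathcal O_1\circ\chi$, and keep the same final core. The extra maps $\iota$, $\chi$, $f^{-n}$ are increasing, with derivatives between $E^{-O(1)}$ and $1$. So the remaining bounds are preserved. $\Box$

\subsection{The chain of folds}

{\bf Proof of Theorem \ref{flat}.} Reversing both circles if necessary, assume that $\psi>0$ in (h1). The map $H(x)=H_n(x-\tau)$ is an inverse branch of $h+\tau$. Fix a large $n=n(C_0)$ and apply Lemma~\ref{window} with
$$F=h,\qquad P=H\circ H-\tau,\qquad g=H\circ H.$$
Here the lift of $P$ is chosen so that $P(0,\tau)$ has a zero at a bounded $\tau$, and the lift of $g$ so that its values are near $[1,2]$. Both maps are increasing.

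We obtain a real core together with two increasing inverse branches. The branch $\mathcal I=\iota$ goes from $\mathcal D$ to the incoming circle and has $\mathcal I(a)=0$. The branch $\mathcal O=\chi$ goes from $U$ to $V$. Every point of the outgoing circle has a lift in $[1,2]\subset U$.

Put $k=4N+2$, $D=10C_0+100$ and $l_k=30$. For $j=k-1,\dots,0$, in this order, choose $K_j$ so that
$$A_{K_j}\ge2D\prod_{i=j+1}^k(2l_i),$$
and put $l_j=30L_{K_j}$. Let $M_0=1/|s|$. By (h3), there are critical points $c_1,\dots,c_k$ such that the numbers $M_j=1/|h(c_j)|$ satisfy
$$M_{j-1}^{l_j}\le M_j\le M_{j-1}^{2l_j}.$$
Put $M=M_k$, $\delta=M^{-D}$ and $\rho=\delta^2$. Then $M_j^{-A_{K_j}}\le\rho$ for $j<k$.

Put $t_j=c_j\pm\delta$ and $s_j=h(t_j)$ for $1\le j\le k$; the signs are chosen at the end. Put $s_0=s$ and $t_{k+1}=t$. By (h3) and the Cauchy estimates, $h$ is univalent on the disc $|x-t_j|<\delta/2$, and $|h'|\le M^{3C_0}\delta$ there. Also $s_j=(1+o(1))h(c_j)$.

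For $j=0,\dots,k-1$ in turn, apply Lemma~\ref{connect} to the current core, with $K=K_j$, with $M_j$ in place of $M$, and with
$$E=M_j^{1/L_{K_j}},\qquad t(a)=\mathcal O(t_{j+1}),\qquad s(a)=\mathcal I^{-1}(s_j)-a.$$
Then replace the core by the new one, and compose $\mathcal I$ and $\mathcal O$ with the new branches. After step $j$, the complexity and the numbers $1/|\mathcal I'|$, $1/|\mathcal O'|$ are at most $M_j^{10}$. By the choice of $l_{j+1}$, the hypotheses hold at the next step. They hold at the first step if $|s|$ is small.

Step $j$ produces an inverse branch $\Xi_j=\mathcal I\circ(a+S)\circ\mathcal O$, formed with the branches $\mathcal I,\mathcal O$ current at that step. It is univalent on $U$, and the later steps do not change it, because its parameter is frozen. It satisfies
$$|\Xi_j(t_{j+1})-s_j|\le\rho,\qquad |\Xi_j'(t_{j+1})|\ge M^{-3},$$
and $\Xi_j'$ has the sign of $s_j$. By the Koebe theorem, $\Xi_j^{-1}$ is defined on the disc $|x-s_j|<\rho$, has derivative at most $M^4$ there, and takes this disc within $2M^4\rho<\delta/2$ of $t_{j+1}$. So $h\circ\Xi_j^{-1}$ maps the disc univalently into $|x-s_{j+1}|<\rho$, with derivative at most $M^{4+3C_0}\delta\le\delta^{1/2}$.

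For the last link, use the last core at $a=a_*$ and put $\Xi_k=\mathcal I\circ\ell_\infty(\cdot,\tau)\circ\mathcal O$. This map is increasing, with derivative at least $M^{-3}$. Define
$$\Theta=\Xi_k^{-1}\circ h\circ\Xi_{k-1}^{-1}\circ\dots\circ h\circ\Xi_0^{-1}.$$
Only $\Xi_k$ depends on $\tau$. The point to which $\ell_\infty^{-1}$ is applied in $\Theta(s)$ is $a_*+o(1)$. By Lemma~\ref{passage}(iii), its image moves monotonically over the real diameter of $V$ as $\tau$ varies. So we can choose $\tau=\tau(\theta)$ continuously with $\Theta(s)=t+\theta\rho$.

The map $\Theta$ is then realisable and univalent on $|x-s|<\rho$, and
$$|\Theta'(s)|\le M^4\delta^{k/2}<\rho^N.$$
Finally, replacing $t_k=c_k+\delta$ by $c_k-\delta$ changes the sign of $h'(t_k)$ and of no other factor in $\Theta'(s)$. So either sign of $\Theta'(s)$ can be obtained. This proves Theorem~\ref{flat}, and with it Theorems~\ref{criterion} and~\ref{main}. $\Box$

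\end{document}
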